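\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{Conjecture}{Conjecture}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\def\RR{\mathbb R}\def\DD{\mathbb D}
\def\cX{\mathcal X}\def\cU{\mathcal U}\def\cO{\mathcal O}\def\cG{\mathcal G}
\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cT{\mathcal T}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{Id}

\begin{document}
\title{Singular hyperbolicity and attractors\\ for generic three-dimensional vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
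We prove that, for an open and dense set of $C^1$ vector fields on a closed three-manifold, every chain-recurrence class containing a singularity is singular hyperbolic. We also prove that, generically, the basins of the singular hyperbolic attractors cover an open and dense subset of the manifold. Crovisier and Yang obtained these properties far from homoclinic tangencies; here that assumption is removed. Their density conjecture becomes equivalent to its non-singular case, which remains open.

The main new tool is a perturbation which sends a prescribed orbit to a sink, using an ergodic measure without positive Lyapunov exponent.
\end{abstract}

\section{Introduction}

\subsection{Singular hyperbolicity in the presence of tangencies}
Let $M$ be a closed Riemannian three-manifold and $\cX^1(M)$ its space of $C^1$ vector fields. The flow of $X$ is denoted by $\varphi_t$ or $\varphi^X_t$. Because of the Lorenz attractor, hyperbolicity is not dense in $\cX^1(M)$, and Morales, Pacifico and Pujals~\cite{MPP} proposed a weaker notion. An invariant compact set is \emph{singular hyperbolic} if, for $X$ or for $-X$, the tangent flow has a dominated splitting $E^s\oplus E^{cu}$ which uniformly contracts $E^s$ and uniformly expands the area of the planes of $E^{cu}$. Hyperbolic sets, and in particular sinks, are included. A vector field is singular hyperbolic if finitely many such sets cover its chain-recurrent set.

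Crovisier and Yang~\cite{CY1} proved the $C^1$ case of a conjecture of Palis: every $X\in\cX^1(M)$ is a limit of singular hyperbolic vector fields or of vector fields with a homoclinic tangency. Their work extends~\cite{PS,ARH,GY}. The dichotomy does not describe the vector fields that are limits of tangencies, and they conjectured that this alternative is superfluous.

\begin{Conjecture}[Crovisier--Yang]
Singular hyperbolic vector fields are dense in $\cX^1(M)$.
\end{Conjecture}

As an important case, they asked to exclude non-trivial chain-recurrence classes through a singularity with a complex eigenvalue. We prove the conjecture for all the classes which contain a singularity, and for the limit sets of an open and dense set of points. An \emph{attractor} is a transitive set which is the maximal invariant set of a trapping region.

\begin{maintheorem}
Let $M$ be a closed three-manifold.
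\begin{enumerate}
\item There is an open and dense set $\cO\subset\cX^1(M)$ such that, for $X\in\cO$, each singularity is hyperbolic, and its chain-recurrence class either is reduced to the singularity or is a singular hyperbolic attractor or repeller.
\item For $X$ in a dense G$_\delta$ subset of $\cX^1(M)$, the union of the basins of the singular hyperbolic attractors is open and dense in $M$.
\end{enumerate}
\end{maintheorem}

By~\cite{MPP}, a singularity of $X\in\cO$ which is not isolated in the chain-recurrent set is therefore Lorenz-like: for $X$ or $-X$, its eigenvalues are real and satisfy $\lambda_1<\lambda_2<0<-\lambda_2<\lambda_3$. The dichotomy of~\cite{CY1} takes a sharper form.

\begin{Corollary}\label{c.dichotomy}
Any vector field is a limit of vector fields in $\cO$ which are singular hyperbolic or have a homoclinic tangency inside a class without singularity.

The conjecture holds on all closed three-manifolds if and only if, on all closed three-manifolds, hyperbolicity is $C^1$-dense among non-singular vector fields.
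\end{Corollary}

We do not prove this non-singular statement. It contains Smale's conjecture on the $C^1$-density of hyperbolic surface diffeomorphisms. We do obtain the part of that conjecture which concerns typical points.

\begin{Corollary}\label{c.surface}
For a $C^1$-generic diffeomorphism of a closed surface, the union of the basins of the hyperbolic attractors is open and dense. In particular, the union of the stable manifolds of the periodic orbits is dense.
\end{Corollary}

Ara\'ujo~\cite{A} for surfaces and Morales~\cite{Mo} for three-dimensional flows showed that the basins have full volume for generic systems with finitely many sinks. Crovisier and Pujals~\cite{CP} proved their density for diffeomorphisms far from homoclinic bifurcations. The density of stable manifolds is a conjecture of Bonatti; see~\cite{GYZ}, where it is proved for flows far from tangencies. The second item of the Main Theorem fails in dimension four, as one sees by suspending the examples of~\cite{BLY}.

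\subsection{Lyapunov stable classes}
A \emph{critical element} is a singularity or a periodic orbit. A class is \emph{Lyapunov stable} if it has arbitrarily small forward invariant neighborhoods. Generically, a non-trivial class containing a singularity is Lyapunov stable for $X$ or for $-X$. The first item of the Main Theorem thus comes from the following result.

\begin{theoremalph}\label{t.stable}
For $X$ in a dense G$_\delta$ subset of $\cX^1(M)$, every Lyapunov stable chain-recurrence class containing a critical element is a singular hyperbolic attractor.
\end{theoremalph}

The closest argument is due to Potrie~\cite{P}. He showed that a Lyapunov stable homoclinic class of a generic diffeomorphism has a dominated splitting, provided it contains a periodic orbit which does not expand volume. Otherwise Gourmelon's lemma~\cite{G} would create a sink attracting a part of an unstable manifold of the class. We follow this scheme. The difficulty is that the class may have no periodic orbit, or only volume expanding ones.

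\subsection{Sending an orbit to a sink}
A point is \emph{aperiodic} if it lies on no critical element. Let $J(x)$ be the set of limits of sequences $\varphi_{t_n}(x_n)$ with $x_n\to x$ and $t_n\to+\infty$. If $x$ belongs to the unstable manifold of a hyperbolic critical element, let $P(x)$ be the closure of its backward orbit; otherwise let $P(x)=\{x\}$. For an ergodic measure $\mu$ not supported on a singularity, we denote by $\lambda^-\leq\lambda^+$ the exponents of the linear Poincar\'e flow $\psi_t$, which $D\varphi_t$ induces on the normal bundle $X^\perp$. Their sum is $\int\dv X\,d\mu$.

\begin{theoremalph}[Capture]\label{t.capture}
Let $X$ be a $C^\infty$ vector field on $M$ and $x$ an aperiodic point. Assume that $J(x)$ carries an ergodic measure $\mu$, not supported on a critical element, with $\lambda^+\leq0$. Then any $C^1$-neighborhood of $X$ contains a vector field which coincides with $X$ near $P(x)$ and for which $x$ belongs to the basin of a periodic sink.
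\end{theoremalph}

Ma\~n\'e's ergodic closing lemma~\cite{Ma} gives a sink near the support of $\mu$, but the orbit of $x$ may be deviated by the perturbation long before it reaches the basin. We build the sink differently, so that the support of the perturbation lies in the basin, except for a thin layer. The connecting lemma then carries the orbit of $x$ across this layer.

\subsection*{Structure of the paper}
Section~\ref{s.tools} recalls the connecting lemma and some properties of cross-sections. Section~\ref{s.plane} contains two lemmas of plane geometry, used in Section~\ref{s.capture} to prove Theorem~\ref{t.capture}. Section~\ref{s.dissipative} connects orbits to almost dissipative periodic orbits. The remaining results are proved in Section~\ref{s.generic}.

\section{Connections and cross-sections}\label{s.tools}

\subsection{Connecting lemma}
We use Hayashi's connecting lemma~\cite{H,WX} in the uniform form of Wen~\cite{W}.

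\begin{Theorem}\label{t.connecting}
Let $z$ be an aperiodic point of $X\in\cX^1(M)$ and $\cU$ a neighborhood of $X$. There exist $t_0,\delta_0>0$, $\Lambda_0>1$ and a neighborhood $\cU_1\subset\cU$ of $X$ with the following property. Consider $X_1\in\cU_1$, $z'\in B(z,\delta_0)$, $0<\delta\leq\delta_0$, and two points $p,q$ outside the tube $\Delta=\bigcup_{0\leq t\leq t_0}B(\varphi^{X_1}_t(z'),\delta)$. If the forward $X_1$-orbit of $p$ and the backward $X_1$-orbit of $q$ meet the \emph{small ball} $B(z',\delta/\Lambda_0)$, then $q$ is on the forward orbit of $p$ for some $Y\in\cU$ equal to $X_1$ outside $\Delta$.
\end{Theorem}

The usual statement has $z'=z$. The general case follows, with other constants, by conjugating by a diffeomorphism $C^2$-close to the identity which sends $z'$ to $z$.

We write $x\prec y$ when $y\in J(x)$. This depends only on the orbits of $x$ and $y$.

\begin{Lemma}\label{l.chain}
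Let $x$ be aperiodic, $\gamma$ a hyperbolic critical element and $w\in W^s(\gamma)\setminus\gamma$. Assume that $x\prec w$, or that $x\prec y\prec w$ with $y$ aperiodic. Then $x\in W^s(\gamma)$ for some vector fields arbitrarily close to $X$ and equal to $X$ near $P(x)\cup\gamma$.
\end{Lemma}
\begin{proof}
We may assume that the points lie on distinct orbits. Given $\cU$, apply Theorem~\ref{t.connecting} at $w$ to get $\cU_1$, then at $\varphi_1(x)$ for $\cU_1$ to get $\cU_2$, then at $y$ for $\cU_2$. Fix $q$ on the forward orbit of $w$, beyond the tube. Take the three tubes so thin that their closures are disjoint and avoid $P(x)$, $\gamma$ and the forward orbit of $q$, and so that $\varphi_{[0,1]}(x)$ and the arc from $w$ to $q$ meet only their own tube.

A perturbation in the tube of $y$ produces an orbit from the small ball at $\varphi_1(x)$ to a point $q'$ of the small ball at $w$. (If $x\prec w$, such an orbit already exists.) A perturbation in the tube of $\varphi_1(x)$ connects $x$ to $q'$, and one in the tube of $w$ connects $x$ to $q$.
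\end{proof}

A connection between invariant manifolds of hyperbolic critical elements which is broken by a $C^1$-small perturbation can be restored by a small push near one of its points. Hence a vector field with such a connection can be approximated by smooth ones which keep the connection and are linear near a given hyperbolic singularity.

\subsection{Adapted cross-sections}
Let $X$ be smooth and $\mu$ an ergodic measure not supported on a critical element. It induces a finite non-atomic measure $\nu$ on any small transverse disc $\Sigma_0$, which we identify with a disc of $\RR^2$. As in~\cite{LS}, an open round disc $\Sigma$ with closure in $\Sigma_0$ is \emph{adapted} if $\log d(\cdot,\partial\Sigma)\in L^1(\nu)$. By Fubini's theorem this holds for any center and almost every radius.

\begin{Lemma}\label{l.section}
Let $V$ be a finite union of adapted discs with disjoint closures and $\nu(V)>0$, and let $R$ be the first return map to $V$. There is $g\in L^1(\nu|_V)$ such that, for almost every $y$, the maps $R^{\pm1}$ are smooth on $B(y,e^{-g(y)})\subset V$, with first and second derivatives bounded by $e^{g(y)}$.
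\end{Lemma}
\begin{proof}
The return time $t(y)$ is integrable. Let $\ell(y)$ be the distance from the arc $\varphi_{[0,t(y)]}(y)$ to $\partial V$. Up to a constant, $|\log\ell(y)|$ is bounded by the sum of $|\log d(w,\partial V)|$ over the points $w$ where the arc meets $\Sigma_0$. By Kac's formula it is integrable.

The first two derivatives of $\varphi_t$ grow at most exponentially. So for some constant $C$, the orbits starting at distance less than $\ell(y)e^{-C(t(y)+1)}$ from $y$ follow the arc without meeting $\partial V$. On this ball $R$ is smooth, with derivatives bounded by $e^{C(t(y)+1)}$. The same holds for $R^{-1}$.
\end{proof}

The next statement is Katok's closing lemma~\cite{K}. A \emph{saddle} is a hyperbolic periodic orbit $\gamma$ which is neither a sink nor a source. For any periodic orbit, $\dv(\gamma)$ denotes the time average of the divergence.

\begin{Proposition}\label{p.katok}
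Assume that $\lambda^+>0$ and $\int\dv X\,d\mu\leq0$. For any $\varepsilon>0$ there are a saddle $\gamma$ with $\dv(\gamma)<\varepsilon$, an aperiodic point $y\in\supp\mu$ and $w\in W^s(\gamma)\setminus\gamma$ such that $y\prec w$.
\end{Proposition}
\begin{proof}
We have $\lambda^-<0<\lambda^+$. By Lemma~\ref{l.section}, the return map to an adapted disc has tempered Lyapunov charts (see~\cite{KS,LS}), so that Katok's shadowing applies. Take a typical point $y$ and a large return $R^n(y)$ close to $y$ in the same Pesin block. This piece of orbit is shadowed in the charts by a saddle $\gamma$, whose local stable manifold meets the local unstable manifold of $y$ at a point $w$. Since $y$ is backward recurrent, $y\in\alpha(w)$. Hence $y\prec w$ and $w\notin\gamma$.

The charts can be taken so small that $\log|\det DR|$ is almost constant on each of them. The bound on $\dv(\gamma)$ then follows from Birkhoff's theorem and Liouville's formula.
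\end{proof}

\section{Ellipses and moats}\label{s.plane}

\subsection{Contraction along minor axes}
A thin ellipse can be contracted along its minor axis by a $C^1$-small perturbation supported very close to it. This fails for the major axis. We show that when the cocycle does not expand, minor axes are enough. All the ellipses below are closed and centered at $0$, and $\DD$ is the closed unit disc.

\begin{Lemma}\label{l.ellipse}
Let $\kappa\in(0,1)$, $A_0,\dots,A_{L-1}\in GL(2,\RR)$ and $A_{m,l}=A_{l-1}\cdots A_m$. Assume that $\|A_{0,m}\|\leq K$ and $\|A_{m,L}\|\leq K$ for $0\leq m\leq L$, and define $G$ by
$$e^{2G}=\frac{(1+\kappa)^L}{(L+1)K^3}.$$
There exist ellipses $E_0,\dots,E_L$ with inradii $w_0=1,w_1,\dots,w_L$ and linear maps $H_0,\dots,H_{L-1}$ such that:
\begin{enumerate}
\item $H_mE_m\subset E_m$, \ $E_{m+1}=A_mH_mE_m$, \ and $|H_mv-v|\leq\kappa w_m$ for $v\in E_m$;
\item $A_{0,L}E_0\subset(L+1)K^2\,\DD$ \ and \ $E_L\subset e^{-G}\DD$.
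\end{enumerate}
\end{Lemma}
\begin{proof}
We start from $E_L=\DD$, argue backwards, and normalize at the end. Let $E_m$ be obtained from $A_m^{-1}E_{m+1}$ by stretching a minor axis by the factor $1+\kappa$, and let $H_m$ be the inverse of this stretching. The first item holds.

Since $E_m\subset A_{0,m}E_0$, we have $w_m\leq Kw_0$ for all $m\leq L$. Since $E_m\subset A_m^{-1}E_{m+1}+w_m\DD$, we get
$$A_{0,L}E_0\subset\sum_{m=0}^{L}w_mA_{m,L}\DD\subset(L+1)K^2w_0\,\DD.$$
The ellipse $A_{0,L}E_0$ has area $\pi(1+\kappa)^L$ and inradius at most $Kw_0$. Hence $(1+\kappa)^L\leq(L+1)K^3w_0^2$, that is, $w_0\geq e^G$. It remains to divide all the ellipses by $w_0$.
\end{proof}

\subsection{Most points have moats}
Given $\eta>0$, a number $r$ is a \emph{moat radius} at $p$ for a set $F\subset\RR^2$ if no $q\in F$ satisfies $(1-4\eta)r\leq|q-p|\leq(1+4\eta)r$.

\begin{Lemma}\label{l.moat}
There is an absolute constant $\eta\in(0,1/100)$ with the following property. Let $F=\{p_{-n},\dots,p_{2n}\}$ consist of distinct points of $\RR^2$. Then at least $3n/4$ indices $k\in\{1,\dots,n\}$ satisfy: for every $0<\rho\leq\min_{k<l\leq k+n}|p_l-p_k|$, the interval $[\rho,4\rho]$ contains a moat radius at $p_k$ for $F$.
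\end{Lemma}
\begin{proof}
Take $\eta=2^{-q}$. A half-open dyadic square is \emph{occupied} if it meets $F$. For an occupied square $Q$ of side $t$, let $N(Q)$ be the number of its occupied subsquares of side $\eta t$. The number $N_j$ of occupied squares of side $2^{-j}$ is non-decreasing in $j$ and at most $3n+1$. Therefore
$$\sum_Q(N(Q)-1)=\sum_{j\in\mathbb Z}(N_{j+q}-N_j)\leq q(3n+1).$$

Assume that the property fails for $k$ and $\rho$, and let $t$ be the power of $2$ in $(\rho/2,\rho]$. None of the numbers $2t+40\eta ti$, for integers $0\leq i\leq1/(20\eta)$, is a moat radius. So $B(p_k,5t)$ contains at least $1/(20\eta)$ points of $F$ at mutual distance at least $8\eta t$. This ball meets at most $121$ squares of side $t$, and one of them satisfies $N(Q)\geq2^q/2420$. We charge $k$ to it.

The points charged to a square $Q$ of side $t$ are $t$-separated and $5t$-close to $Q$, so there are at most $200$ of them. The number of failing indices is thus at most $200\,q(3n+1)/(2^q/2420-1)$. This is less than $n/4$ when $q$ is large.
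\end{proof}

\section{Capture by a sink}\label{s.capture}
In this section we prove Theorem~\ref{t.capture}.

\medskip\noindent{\bf Standing assumptions.} We fix $X,x,\mu$ as in the theorem, a neighborhood $\cU$ of $X$, and the constant $\eta$ of Lemma~\ref{l.moat}.

\subsection{Choice of constants}
Take an aperiodic point $z\in\supp\mu$ outside the orbit of $x$. Theorem~\ref{t.connecting} gives $t_0,\delta_0,\Lambda_0,\cU_1$. Let $\varepsilon>0$ be such that $\cU_1$ contains the ball of radius $2\varepsilon$ around $X$. Applied at $\varphi_1(x)$ to the ball of radius $\varepsilon$, the same theorem gives a time $t_1$.

Choose an adapted transverse disc $\Sigma$ centered at $\varphi_{t_0+1}(z)$, so small that $W=\varphi_{[-t_0-2,1]}(\overline\Sigma)$ is an embedded flow box disjoint from $P(x)\cup\varphi_{[0,t_1+1]}(x)$. If $\Sigma$ is small enough, Theorem~\ref{t.connecting} with $z'=\varphi_{-t_0-1}(p)$ gives $\Lambda>1$ such that:
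\begin{itemize}
\item[(C)] Let $X_1\in\cU_1$ coincide with $X$ on $\varphi_{[-t_0-2,0]}(\Sigma)$. Let $p\in\Sigma$ be on the forward $X_1$-orbit of $x$, and let $p'$ be such that the disc $B=B(p,\Lambda|p-p'|)$ is contained in $\Sigma$. Then $p'$ is on the forward orbit of $x$ for some $Y\in\cU$ equal to $X_1$ outside $\varphi_{[-t_0-2,-1/2]}(B)$.
\end{itemize}

Let $T$ be the first return map to $\Sigma$, and normalize $\nu$ so that $\nu(\Sigma)=1$. If $h$ is a compactly supported diffeomorphism of $\Sigma$ which is $C^1$-close to the identity, the linear isotopy from $\id$ to $h$ defines a $C^1$-small perturbation of $X$, supported in $\varphi_{[0,1]}(\supp h)$, whose return map is $T\circ h$. Set $\zeta=\eta/(10\Lambda)$, and fix $\kappa\in(0,1)$ so small that this perturbation has size less than $\varepsilon$ whenever $\|Dh-\id\|\leq6\kappa/\zeta$. Finally set
$$\theta=\frac{\log(1+\kappa)}{1000},\qquad \eta'=\frac{\eta}{100},\qquad c_0=\log\frac{16}{\eta\eta'}.$$
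Let $L$ be a large integer and $K=e^{\theta L}$. The number $G$ of Lemma~\ref{l.ellipse} then satisfies $G\geq400\,\theta L$ and $G\geq50\,c_0$.

\subsection{Funnels}
\paragraph{The tower.}
Since $\lambda^+\leq0$, Kingman's theorem shows that $\frac1n\log^+\|DT^n(y)\|$ and $\frac1n\log^+\|DT^n(T^{-n}y)\|$ tend to $0$ almost everywhere and in $L^1$. For $L$ large, the matrices $A_m=DT(T^my)$ therefore satisfy the assumption of Lemma~\ref{l.ellipse} on a set $\Omega$ of measure larger than $0.9$. Intersecting $\Omega$ with a suitable level of a Rokhlin tower of height $L+1$ and measure $0.9$, we get a compact set $\Omega_0\subset\Omega$ such that $\nu(\Omega_0)>1/(2L)$, the maps $T,\dots,T^L$ are smooth near $\Omega_0$, and $\Omega_0,\dots,T^L\Omega_0$ are disjoint.

By the Vitali--Besicovitch theorem there are finitely many arbitrarily small adapted discs $V_i$, centered on $\Omega_0$ and with disjoint closures, whose union $V$ satisfies $\nu(V)>1/(2L)$. The sets $\overline V,\dots,T^L\overline V$ are disjoint. Let $R=T^\tau$, with $\tau>L$, be the first return map to $V$. It is ergodic for the normalized restriction $\nu_V$ of $\nu$.

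We apply Lemma~\ref{l.ellipse} at the center of each $V_i$, omitting the index $i$ from the notation, and endow $V_i$ with the norm whose unit ball is $E_0$. This norm is at most the initial one. We embed the $V_i$ isometrically in a Euclidean plane, far from each other. The new distance is denoted by $d$ and its closed balls by $D(y,r)$.

\paragraph{The perturbations.}
Let $\chi_m$ be a smooth function with values in $[0,1]$, equal to $1$ on $E_m$, supported in $E_m+\zeta w_m\DD$, with gradient at most $2/(\zeta w_m)$. The map $h_m(v)=v+\chi_m(v)(H_mv-v)$ satisfies $\|Dh_m-\id\|\leq5\kappa/\zeta$.

Consider a ball $U=D(y,(1+\eta)r)\subset V_i$. The charts
$$\Phi_m(v)=T^m(y+rA_{0,m}^{-1}v),\qquad 0\leq m\leq L,$$
send $(1+\eta)E_m$ into $T^mU$ and satisfy $T\circ\Phi_m=\Phi_{m+1}\circ A_m$. As the $V_i$ are small, $r^{-1}D\Phi_m$ is as close to the identity as we wish.

\begin{Definition}
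The \emph{funnel} with center $y$ and radius $r$ is the diffeomorphism $h$ of $\Sigma$ equal to $\Phi_mh_m\Phi_m^{-1}$ on $S_m=\Phi_m(E_m+\zeta w_m\DD)$ for $0\leq m<L$, and to the identity elsewhere. Its \emph{territory} is $U$, its \emph{entrance} is $D(y,r)$, and its \emph{inner disc} is $D(y,(1-\eta)r)$.
\end{Definition}

We have $\|Dh-\id\|\leq6\kappa/\zeta$. The map $h$ preserves each $T^mU$, and $T\circ h$ sends $\Phi_m(tE_m)$ onto $\Phi_{m+1}(tE_{m+1})$ for $t\leq1$. Funnels with disjoint territories have disjoint supports, so they are realized together by an $\varepsilon$-perturbation of $X$. The new return map $\widetilde R$ to $V$ coincides with $R$ outside the territories. On an entrance it is
$$\widetilde R(u)=R(y+H(u-y)),\qquad H=A_{0,L}^{-1}(A_{L-1}H_{L-1})\cdots(A_0H_0).$$
Note that $HE_0\subset E_0$ and $A_{0,L}HE_0=E_L$.

\begin{Lemma}\label{l.loss}
If $L$ is large, there are a small $\delta>0$ and a function $a\geq0$ with $\int a\,d\nu_V\leq G/50$ such that, for almost every $y$, the map $R$ is smooth on $D(y,\delta e^{-a(y)})\subset V$ and satisfies there, for the new norms,
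$$\|DR\|\leq e^{a(y)},\qquad\|DR\cdot H\|\leq e^{a(y)-G}.$$
\end{Lemma}
\begin{proof}
For each $\delta$, let $a_\delta(y)$ be the infimum of the non-negative values for which these properties hold. It is integrable by Lemma~\ref{l.section}. By the second item of Lemma~\ref{l.ellipse}, as $\delta\to0$ it decreases to a limit bounded by
$$\log(2(L+1)K^2)+\log^+\|DT^{\tau(y)-L}(T^Ly)\|.$$
The first term is at most $3\theta L$.

For the second, fix $L_0$, independently of $L$, with $\int\log^+\|DT^{L_0}\|\,d\nu\leq\theta L_0$. Cut the time interval $[L,\tau(y))$ into blocks of length $L_0$ and two shorter ends, and average over the $L_0$ possible offsets. By Kac's formula, the integral of the second term over $V$ for $\nu$ is at most $\theta+\int_Z\log^+\|DT\|\,d\nu$, where the set $Z$ coming from the ends has measure at most $2L_0/L$. This is less than $2\theta$ for $L$ large, so the mean for $\nu_V$ is less than $4\theta L$.

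For $\delta$ small, $a=a_\delta+1$ has mean at most $8\theta L\leq G/50$.
\end{proof}

\subsection{A trap made of funnels}
\begin{Proposition}\label{p.trap}
There exist a non-empty finite family of funnels, with centers in $\supp\mu$ and disjoint territories, and a compact set $I\subset V$ such that:
\begin{enumerate}
\item $\widetilde R$ is continuous on $I$ and on the entrances, and sends them into $I$;
\item $I$ meets each territory only inside its inner disc;
\item every point of $I$ converges to a periodic sink of $\widetilde R$.
\end{enumerate}
\end{Proposition}
\begin{proof}
\emph{Step 1. Good points.} Let $\delta'=\delta e^{-G}/10$ and, for a large integer $n$,
$$s(y)=\min\{\delta',\,d(y,Ry),\dots,d(y,R^ny)\}.$$
This is positive almost everywhere. We say that $y$ is \emph{good} if $s(y)<\delta'$ and if, for each $0<\rho\leq s(y)$, the interval $[\rho,4\rho]$ contains a moat radius at $y$ for $\{R^ky:|k|\leq n\}$. Otherwise $y$ is \emph{bad}. By Lemma~\ref{l.moat} and the invariance of $\nu_V$, the second condition has probability at least $3/4$. By Poincar\'e recurrence, we can fix $n$ so that the good points have measure at least $1/2$.

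We have $s(Ry)\leq e^{a(y)}s(y)$. This is clear if $e^{a(y)}s(y)\geq\delta'$; otherwise apply Lemma~\ref{l.loss} to $y$ and to the iterate which realizes $s(y)$. The function $f_N=\max(\log s,-N)$ is bounded, so
$$\int(f_N-f_N\circ R)^+d\nu_V=\int(f_N\circ R-f_N)^+d\nu_V\leq\int a\,d\nu_V.$$
By Fatou's lemma, $b=\log^+(s/(s\circ R))$ has mean at most $G/50$.

\medskip\noindent
\emph{Step 2. Choice of a piece of orbit.} The function $\phi=a+b+c_0-G\,\mathbf 1_{\rm good}$ has negative mean. Along a typical orbit its Birkhoff sums therefore reach a maximum. Starting at that time, we get an orbit $y_k=R^ky_0$ in $\supp\mu$ with $\sum_{i<k}\phi(y_i)\leq0$ for all $k\geq0$. In particular $y_0$ is good. Define
$$\rho_0=s(y_0),\qquad\rho_{k+1}=\rho_k\exp\big(a(y_k)+c_0-G\,\mathbf 1_{\rm good}(y_k)\big).$$
Then
\begin{equation}\label{e.rho}
\rho_k\leq s(y_0)\exp\Big(-\sum_{i<k}b(y_i)\Big)\leq\min(s(y_0),s(y_k)).
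\end{equation}
Choose a moat radius $r_0\in[\rho_0,4\rho_0]$ at $y_0$, and let $j\leq n$ be the first positive index such that $d(y_j,y_0)\leq r_0$. For $0<k\leq j$ choose $r_k\in[\eta'\rho_k,4\eta'\rho_k]$, which is a moat radius if $y_k$ is good. Set
$$U_k=D(y_k,(1+\eta)r_k),\qquad I_k=D(y_k,\eta r_k),\qquad I=I_1\cup\dots\cup I_j.$$

\noindent
\emph{Step 3. Relative positions.} We claim the following.
\begin{itemize}
\item[(i)] $r_j\leq r_0$ and $I_j\subset D(y_0,(1-\eta)r_0)$.
\item[(ii)] $U_k\cap U_0=\emptyset$ for $0<k<j$.
\item[(iii)] If $0<k<l<j$ and $U_k\cap U_l\neq\emptyset$, then $r_k\leq r_l$ and $D(y_k,2r_k)\subset D(y_l,2r_l)$. If moreover $y_l$ is good, then $D(y_k,2r_k)\subset D(y_l,(1-\eta)r_l)$.
\end{itemize}
The moat gives $d(y_j,y_0)<(1-4\eta)r_0$, and (i) follows from~\eqref{e.rho}.

For (ii), the moat gives $d_k:=d(y_k,y_0)>(1+4\eta)r_0$. By~\eqref{e.rho}, $r_k\leq4\eta'd(y_k,y_j)\leq8\eta'd_k$. So $U_k$ is at distance at least $(1-16\eta')d_k>(1+\eta)r_0$ from $y_0$.

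For (iii), we have $r_k\leq4\eta'd(y_k,y_l)$ by~\eqref{e.rho}, and $d(y_k,y_l)\leq(1+\eta)(r_k+r_l)$. Hence $d(y_k,y_l)\leq(1+2\eta)r_l$ and $r_k\leq\eta r_l/10$. If $y_l$ is good, the moat improves the first bound to $d(y_k,y_l)<(1-4\eta)r_l$. This proves the claim.

\medskip\noindent
\emph{Step 4. Choice of the funnels.} An index $0<l<j$ is \emph{terminal} if $U_l$ meets no $U_{l'}$ with $l<l'<j$. We place a funnel with center $y_l$ and radius $r_l$ for $l=0$, and for each terminal $l$ such that $y_l$ is good. Their territories are disjoint. To each $0<k\leq j$ we associate an index $l=l(k)<j$, with $r_k\leq r_l$, such that one of the following holds:
\begin{itemize}
\item[(a)] $l$ carries a funnel and $I_k$ lies in its inner disc;
\item[(b)] $y_l$ is bad, $I_k\subset D(y_l,2r_l)$, and $U_k$ meets no territory.
\end{itemize}
For $k=j$ we take $l=0$. Let $k<j$. If $U_k$ meets a territory $U_l$, then $l\neq0$ by (ii), and $l\geq k$ because $l$ is terminal. So (a) holds, trivially if $l=k$ and by (iii) otherwise. If $U_k$ meets no territory, repeated use of (iii) gives a terminal $l\geq k$ with $D(y_k,2r_k)\subset D(y_l,2r_l)$. If $y_l$ were good, (iii) would show that $U_k$ meets the territory $U_l$. So (b) holds. The second item of the proposition follows.

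\medskip\noindent
\emph{Step 5. Contraction.} For $l<j$ we have $2r_le^{a(y_l)}\leq8e^G\rho_{l+1}<\delta$, so Lemma~\ref{l.loss} applies on $D(y_l,2r_l)$. Consider $\widetilde R$ on $D(y_l,r_l)$ when $l$ carries a funnel, and $R$ on $D(y_l,2r_l)$ when $y_l$ is bad. In both cases $y_l$ is sent to $y_{l+1}$, and the Lipschitz constant is at most
$$e^{-c_0}\,\frac{\rho_{l+1}}{\rho_l}\leq\frac\eta4\,\frac{r_{l+1}}{r_l}.$$
The image thus lies in the interior of $I_{l+1}$, which gives the first item. Moreover $\widetilde R\colon I_k\to I_{l(k)+1}$ is a contraction when each $I_k$ is endowed with the distance $d/r_k$. Every orbit of the map $k\mapsto l(k)+1$ is eventually periodic, and the third item follows.
\end{proof}

\subsection{Proof of Theorem~\ref{t.capture}}
Let $X+\xi$ realize the funnels of Proposition~\ref{p.trap}. Let $\cT$ be the union of its arcs of orbit from $I$ and from the entrances to their next return in $V$. This set is compact and forward invariant, and its points converge to periodic sinks. If it meets $\varphi_{[0,t_1+1]}(x)$, we are done.

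Otherwise, since the centers of the funnels belong to $J(x)$, Theorem~\ref{t.connecting} at $\varphi_1(x)$ gives an $\varepsilon$-perturbation $X+\xi'$ for which the forward orbit of $x$ meets an entrance. We take the support of $\xi'$ disjoint from $\cT\cup W\cup P(x)$. Let $X_1=X+\xi+\xi'\in\cU_1$. The orbits of $x$ for $X+\xi'$ and for $X_1$ coincide until they first meet one of the sets $S_m$ of one of the funnels, at a point $p=\Phi_m(v)$. If $v\in E_m$, then $p\in\cT$ and we are done.

If $v\notin E_m$, choose $v'\in E_m$ with $|v-v'|\leq\zeta w_m$, and set $p'=\Phi_m(v')\in\cT$. Since $\zeta=\eta/(10\Lambda)$ and $w_m\DD\subset E_m$,
$$B=B(p,\Lambda|p-p'|)\subset\Phi_m(v+4\Lambda\zeta w_m\DD)\subset\Phi_m\big((1+\eta)E_m\setminus(1-\eta/2)E_m\big).$$
All the future returns of $p'$ to $V$ belong to $I$. Any later visit of its orbit to $\Phi_m((1+\eta)E_m)$ is preceded by a visit to the territory of the funnel, hence to its inner disc. That later visit therefore takes place in $\Phi_m((1-\eta)E_m)$.

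Consequently the forward orbit of $p'$ stays at a positive distance from $\varphi_{[-t_0-2,-1/2]}(B)$. Property (C) connects $x$ to $p'$ without changing this orbit or the sink to which it converges. \qed

\section{Dissipative periodic orbits}\label{s.dissipative}

\begin{Definition}
A \emph{dissipative sequence} for $X$ consists of vector fields $Y_n\to X$ in $\cX^1(M)$, hyperbolic periodic orbits $\gamma_n$ of $Y_n$ with $\limsup\dv(\gamma_n)\leq0$, and points $x_n\in W^s(\gamma_n)\setminus\gamma_n$.
\end{Definition}

\subsection{An asymptotic closing lemma}
\begin{Proposition}\label{p.asymptotic}
Let $X$ be smooth, with hyperbolic critical elements. Let $x$ be an aperiodic point such that $\dv X>0$ at every singularity in $J(x)$. Then there is a dissipative sequence with $x_n=x$ and $Y_n=X$ near $P(x)$.
\end{Proposition}
\begin{proof}
The Jacobian of $\varphi_n$ has integral $\operatorname{vol}(M)$, so it is $O(n^3)$ at some point $z_n\in B(x,1/n)$. A limit of the empirical measures of the arcs $\varphi_{[0,n]}(z_n)$ is invariant, is supported in $J(x)$, and gives a non-positive mean to $\dv X$. So does one of its ergodic components $\mu$. By assumption $\mu$ is not supported on a singularity.

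Suppose that $\mu$ is supported on a periodic orbit $\gamma$. Consider arcs of orbit going from points close to $x$ to points close to $\gamma$, and their last entries in a small isolating neighborhood of $\gamma$. These entries accumulate on a point $w\in W^s(\gamma)\setminus\gamma$ which belongs to the orbit of $x$ or to $J(x)$. In the first case there is nothing to do; in the second we apply Lemma~\ref{l.chain}.

Suppose now that $\mu$ is not supported on a critical element. If $\lambda^+>0$, we apply Proposition~\ref{p.katok} and Lemma~\ref{l.chain}. If $\lambda^+\leq0$, we apply Theorem~\ref{t.capture}.
\end{proof}

\subsection{From saddles to sinks}
Two $\psi$-invariant line fields $\cE,\cF$ are \emph{$N$-dominated} if $\|\psi_t|\cE\|\leq\frac12\|\psi_t|\cF\|$ at each point for all $t\geq N$. For a saddle this refers to its stable and unstable lines. If orbits of $Y_n\to X$ are $N$-dominated for a fixed $N$, then the linear Poincar\'e flow of $X$ has a dominated splitting on the non-singular part of their Hausdorff limit.

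Let $Y$ be smooth, and let $\Theta$ be a smooth field of endomorphisms of the normal bundle along a periodic orbit, or compactly supported along an arc of orbit. In tubular coordinates, add to $Y$ the field $\chi(|v|/r)\Theta v$, where $\chi$ is a cut-off function. For $r$ small this has $C^1$-size $O(\|\Theta\|)$, with an absolute constant. It preserves the orbit and adds $\Theta$ to the generator of $\psi$.

We use two linear facts which go back to Ma\~n\'e~\cite{Ma}; see~\cite{BV} for the first and~\cite{BGV} for the second. Given $\varepsilon>0$ and a bound on $\|Y\|_{C^1}$, there is $N$ such that:
\begin{itemize}
\item[(L1)] If $\cE,\cF$ are not $N$-dominated along an aperiodic orbit, then some $\Theta$ with $\|\Theta\|<\varepsilon$, supported on a compact arc, makes the linear flow along this arc send $\cF$ to $\cE$.
\item[(L2)] If a saddle of period at least $N$ is not $N$-dominated, then for some traceless $\Theta$ with $\|\Theta\|<\varepsilon$ the two eigenvalues at the period have the same modulus.
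\end{itemize}

The next lemma is a special case of Gourmelon's isotopic lemma~\cite{G}. We give his argument in the setting of flows.

\begin{Lemma}\label{l.sink}
Consider a dissipative sequence of saddles whose periods tend to infinity and such that, for each $N$, only finitely many $\gamma_n$ are $N$-dominated. Then there are $Z_n\to X$ and points $x'_n$, arbitrarily close to $x_n$, which belong to the basin of a sink of $Z_n$. If the $x_n$ lie on the unstable manifolds of the continuations of a hyperbolic critical element of $X$, so do the $x_n'$.
\end{Lemma}
\begin{proof}
By the remark after Lemma~\ref{l.chain}, we may assume $Y_n$ smooth. All further perturbations take place arbitrarily close to $\gamma_n$, hence away from $P(x_n)$.

Fix $\varepsilon>0$, take $n$ large, and let $\Theta$ be given by (L2). Move linearly from $0$ to $-\varepsilon\id$, and then to $-\varepsilon\id+\Theta$. Along the second segment the determinant at the period has modulus less than $1$, and at its end the spectral radius is less than $1$. Stop when the spectral radius first equals $1$, and continue by adding a small negative multiple of $\id$. We get a path $(\Theta_t)_{t\in[0,1]}$, with $\Theta_0=0$ and $\|\Theta_t\|\leq3\varepsilon$, whose return matrices $A_t$ have real eigenvalues satisfying $|\ell_t^-|<\min(1,|\ell_t^+|)$ and $|\ell_1^+|<1$.

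Take a fine subdivision $(t_k)$ of $[0,1]$, and perform successively the perturbations $\Theta_{t_{k+1}}-\Theta_{t_k}$ with radii $r_0\gg r_1\gg\cdots$. At each point at most one cut-off is non-constant, so their sum has size $O(\varepsilon)$.

Assume that before step $k$ the point $x_n$ lies on the strong stable manifold associated to $\ell^-_{t_k}$. On a fixed transversal rescaled by $1/r_k$, the new return map converges, as $r_k\to0$, to a map which equals $A_{t_k}$ outside a fixed ball and whose $C^1$-distance to $A_{t_k}$ tends to $0$ with the mesh. The strong stable manifold of this map is therefore as close as we wish to the strong stable line of $A_{t_k}$, on bounded sets and uniformly in $k$.

We push the orbit of $x_n$ onto the new strong stable manifold, at one of its last returns before it enters this ball. The push is supported in a disc of fixed rescaled radius which contains no other return, and has size less than $\varepsilon$ when the mesh is small. The pushes for different $k$ have disjoint supports. After the last step $\gamma_n$ is a sink attracting $x_n$, and the total perturbation has size $O(\varepsilon)$.
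\end{proof}

\section{Generic three-dimensional vector fields}\label{s.generic}

\subsection{Known generic properties}
There is a dense G$_\delta$ set $\cG=-\cG$ of vector fields $X$ with the following properties.
\begin{itemize}
\item[(G1)] The critical elements are hyperbolic. At each singularity the divergence is non-zero, the eigenvalues are simple, and no two of them have opposite real parts.
\item[(G2)] A non-trivial class containing a singularity with a one-dimensional unstable manifold is Lyapunov stable, and each unstable separatrix is dense in it. A chain-transitive set which strictly contains a singularity is a whole class \cite[Theorem 8.2]{CY1}.
\item[(G3)] A class containing a saddle is its homoclinic class, and all its saddles are homoclinically related (\cite{BC}, \cite[Proposition 2.1]{CY2}).
\item[(G4)] Lyapunov stable classes have arbitrarily small trapping neighborhoods, and $\omega(x)$ is such a class for a residual set of points $x$ \cite{BC,MP}.
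\item[(G5)] Let $K$ be a chain-transitive set, not reduced to a singularity, on which the linear Poincar\'e flow has a dominated splitting. Then $K$ is hyperbolic if it has no singularity, and singular hyperbolic otherwise \cite[Theorems A, 8.3, 8.4]{CY1}. A singular hyperbolic Lyapunov stable class is a robustly transitive attractor \cite[Theorem A]{CY2}.
\item[(G6)] Let $c$ be a critical element. If $W^u(c_Y)$ meets the basin of a sink for some $Y$ arbitrarily close to $X$, then so does $W^u(c)$ for $X$. The same holds with $W^u(c_Y)$ replaced by an element of a fixed countable basis of open sets of $M$.
\end{itemize}
The conditions in (G6) are open in $Y$. So (G6) only asks that $X$ avoid the boundaries of countably many open sets.

\subsection{Singularities with negative divergence}
The bifurcations used below are classical: they are Shilnikov's loops and the inclination flip, see~\cite{HS}. We include the computations because we need to locate the unstable manifold of the singularity.

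\begin{Proposition}\label{p.loop}
Let $X\in\cG$, and let $C$ be a class which is not singular hyperbolic and contains a singularity $\sigma$ with $\dv X(\sigma)<0$. Then there is a dissipative sequence with $x_n\in W^u(\sigma_{Y_n})$.
\end{Proposition}
\begin{proof}
The class is non-trivial, so it meets both $W^s(\sigma)\setminus\{\sigma\}$ and $W^u(\sigma)\setminus\{\sigma\}$. By (G2) and Lemma~\ref{l.chain}, applied to $X$ or $-X$, there are vector fields $Y$ arbitrarily close to $X$ with a homoclinic loop at the continuation of $\sigma$. We take them smooth and linear near it.

Choose $Z=\pm Y$ so that the unstable manifold is one-dimensional. After rescaling time, $Z$ reads $\dot u=u$, $\dot v=-Sv$ with $(u,v)\in\RR\times\RR^2$. The eigenvalues of $S$ have real parts $0<\alpha\leq\beta$, with $\alpha\neq1$. When they are real we take $S$ diagonal. Note that $Z=Y$ exactly when $\alpha+\beta>1$.

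The loop leaves through $(1,0)$ and comes back through a point $(0,e)$. Use coordinates $(u,y)$ on a transversal $\Pi=\{(u,e+ye')\}$. By arbitrarily small perturbations we can make the transition from $\{u=1\}$ to $\Pi$ equal, near the loop, to a linear isomorphism $\Psi$, and then translate it by any small vector $(m,0)$. For $u>0$ the return map is
$$F(u,y)=(m,0)+\Psi\,u^S(e+ye'),$$
and the separatrix first meets $\Pi$ at $(m,0)$.

\medskip\noindent
\emph{Case 1: $\alpha>1$.} Then $Z=Y$. For $m>0$ small, $F$ is a contraction of $[m/2,2m]\times[-m,m]$ into itself. The separatrix converges to a sink.

\medskip\noindent
\emph{Case 2: $\alpha<1$, and either $S$ has non-real eigenvalues or $Z=-Y$.} Let $g(u)$ be the first coordinate of $\Psi u^Se$. In the non-real case $g(u)=cu^\alpha\sin(\omega\log u+\vartheta)$ with $c\neq0$, and we let $u_0$ be a small zero of $g$. In the real case a preliminary small perturbation ensures that $g(u)=cu^\alpha+c'u^\beta$ with $c\neq0$, and we take any small $u_0>0$.

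Set $m=-g(u_0)+tu_0$ with $t\in[0,2]$. In the coordinates $(\bar u,y)=(u/u_0,y)$,
$$F(\bar u,y)=\big(t+u_0^{\alpha-1}f(\bar u,y),\ O(u_0^\alpha)\big),$$
where the last estimate holds in the $C^1$-topology. Uniformly in $u_0$, the function $f$ is $C^2$-bounded near $(1,0)$ and $\partial_{\bar u}f(1,0)$ is bounded away from zero. Moreover $f(1,0)=0$.

Fix a small $\varepsilon$ and let $Q=\{|\bar u-1|\leq\varepsilon,\ |y|\leq\varepsilon^2\}$. For $u_0$ small, $F|_Q$ is a hyperbolic branch whose image crosses $[0,2]\times[-\varepsilon^2,\varepsilon^2]$ horizontally. So $Q$ contains a saddle fixed point. Its unstable curve meets $\{u=0\}$. Its stable curve crosses $Q$ vertically and depends continuously on $t$. The corresponding orbit $\gamma$ spends a time $|\log u_0|+O(1)$ near $\sigma$ and a bounded time elsewhere. Its mean divergence, for the time direction of $Y$, is thus negative.

If $Z=-Y$, the intersection with $\{u=0\}$ is the required connection. If $Z=Y$, then $m=tu_0$, and the point $(m,0)$ crosses $Q$ horizontally as $t$ varies. For some $t$ it lies on the stable curve.

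\medskip\noindent
\emph{Case 3: $S$ is diagonal and $\alpha<1<\alpha+\beta$.} Then $Z=Y$. After a small perturbation the loop is not in the strong stable axis, so it reaches $\sigma$ tangentially to the weak stable axis. A push of size $o(r)$ at distance $r$ from $\sigma$, which is $C^1$-small, puts it on that axis. Along the loop, let $\cE$ be the normal line field tangent to $W^s(\sigma)$. Let $\cF$ be the invariant normal line field which is parallel to the weak stable axis along the local unstable manifold.

As $Y\to X$, any Hausdorff limit of the loops is a chain-transitive set strictly containing $\sigma$. By (G2) it is $C$. By (G5), for each $N$ the fields $\cE,\cF$ are not $N$-dominated when $Y$ is close enough to $X$. By (L1), a small perturbation which preserves the loop gives $\cF=\cE$.

We now choose the sections in a smaller neighborhood of $\sigma$, with $e=(1,0)$ and $e'=(0,1)$. The equality $\cF=\cE$ means $\Psi_{11}=0$, so
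$$F(u,y)=(m+\Psi_{12}\,yu^\beta,\ \Psi_{21}u^\alpha+\Psi_{22}\,yu^\beta).$$
For $m>0$ set $u=m\bar u$ and $y=m^\alpha\bar y$. Since $\alpha+\beta>1$, as $m\to0$ the map $F$ converges in the $C^1$-topology, locally on $\{\bar u>0\}$, to $(\bar u,\bar y)\mapsto(1,\Psi_{21}\bar u^\alpha)$. The limit sends $(1,0)$ to a fixed point with nilpotent derivative. For $m$ small, the separatrix therefore converges to a sink.
\end{proof}

\subsection{Lyapunov stable classes}
In the next two lemmas, $X\in\cG$ and $C$ is a Lyapunov stable class which is not singular hyperbolic. It contains no sink, and it contains the unstable manifold of each of its critical elements $c$. By (G6):
\begin{itemize}
\item[($*$)] for $Y$ close to $X$, the manifold $W^u(c_Y)$ meets the basin of no sink.
\end{itemize}
The first lemma is Potrie's argument~\cite{P}.

\begin{Lemma}\label{l.potrie}
Any invariant probability measure $\mu$ supported on a non-singular hyperbolic subset of $C$ satisfies $\int\dv X\,d\mu>0$.
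\end{Lemma}
\begin{proof}
Otherwise the shadowing lemma gives, for each $n$, a saddle in $C$ with mean divergence less than $1/n$. By (G3) it belongs to a horseshoe which is $1/n$-dense in $C$. This horseshoe contains a saddle $\gamma_n$ which is $2/n$-dense in $C$ and spends most of its period near the first saddle, so that $\dv(\gamma_n)<2/n$.

The periods tend to infinity. By (G5), for each $N$ only finitely many $\gamma_n$ are $N$-dominated. Fix a saddle $c\subset C$ and, using (G3), points $x_n\in W^u(c)\cap W^s(\gamma_n)$. Lemma~\ref{l.sink} contradicts ($*$).
\end{proof}

\begin{Lemma}\label{l.final}
For any dissipative sequence whose orbits $\gamma_n$ accumulate only on $C$, the conclusion of Lemma~\ref{l.sink} holds along a subsequence.
\end{Lemma}
\begin{proof}
This is clear if infinitely many $\gamma_n$ are sinks. Otherwise we may assume that they are saddles converging to a chain-transitive set $K\subset C$. This set carries an invariant measure with $\int\dv X\,d\mu\leq0$. It is not reduced to a singularity, since singularities are hyperbolic.

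Suppose that along a subsequence the periods are bounded, or the saddles are $N$-dominated for some $N$. By (G1), (G2) and (G5), either $K$ is non-singular and hyperbolic, or $K=C$ is singular hyperbolic. The first possibility contradicts Lemma~\ref{l.potrie}, and the second our assumption on $C$. So Lemma~\ref{l.sink} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.stable}]
Let $X\in\cG$, and let $C$ be a Lyapunov stable class containing a critical element. By (G5) it suffices to show that $C$ is singular hyperbolic. Assume that it is not. We build a dissipative sequence with $x_n\in W^u(c_{Y_n})$, for some critical element $c\subset C$.

If $C$ contains a singularity with negative divergence, this is Proposition~\ref{p.loop}. Otherwise take any $c$, smooth Kupka--Smale vector fields $X_n\to X$, and points $x_n\in W^u(c_{X_n})\setminus c_{X_n}$. Any trapping neighborhood of $C$ contains, for $n$ large, the point $x_n$ and the set $J(x_n)$ of $X_n$. By (G4), the singularities in $J(x_n)$ have positive divergence for $n$ large. Proposition~\ref{p.asymptotic}, applied to each $X_n$, gives the sequence.

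In both cases $\gamma_n\subset\overline{W^u(c_{Y_n})}$, so by (G4) these orbits accumulate only on $C$. Lemma~\ref{l.final} contradicts ($*$).
\end{proof}

\subsection{Proofs of the Main Theorem and its corollaries}
\begin{proof}[Proof of the Main Theorem]
Let $X\in\cG$ and let $\sigma$ be a singularity. If its class is non-trivial, then by (G2) it is Lyapunov stable for $X$ or for $-X$. By Theorem~\ref{t.stable} and (G5), it is a robustly transitive singular hyperbolic attractor or repeller. This property persists under perturbation. If the class is $\{\sigma\}$, it remains trivial, because classes vary upper semi-continuously and $\sigma$ is hyperbolic. There are finitely many singularities, so the first item holds on a neighborhood $\cO$ of $\cG$.

Basins of attractors are open. For the second item, it thus suffices to show that one of them meets any given element $O$ of the basis in (G6). By (G4), choose $x\in O$ such that $C=\omega(x)$ is a Lyapunov stable class. If $C$ is singular hyperbolic, it is an attractor and we are done.

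Otherwise $C$ contains no singularity, by Theorem~\ref{t.stable}. Take smooth Kupka--Smale vector fields $X_n\to X$ and aperiodic points $x_n\to x$ of $X_n$. For any trapping neighborhood of $C$, all the orbits starting near $x$ enter it, for all the vector fields near $X$. So Proposition~\ref{p.asymptotic} applies to $X_n$ and $x_n$ for $n$ large, and gives a dissipative sequence whose periodic orbits accumulate only on $C$. By Lemma~\ref{l.final} and (G6), the set $O$ meets the basin of a sink of $X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.dichotomy}]
A singular hyperbolic class contains no homoclinic tangency. The first assertion follows by applying the dichotomy of~\cite{CY1} inside $\cO$.

Without singularities, singular hyperbolicity is hyperbolicity, so the conjecture implies the non-singular statement. Conversely, assume that statement and let $X\in\cO$ be smooth. Its singular classes $C_1,\dots,C_k$ are isolated in the chain-recurrent set. By the smooth version of Conley's theorem~\cite{FP}, there is a smooth function $f$ with $Xf<0$ outside the chain-recurrent set, which is constant on each class and takes distinct values on distinct classes. For $\delta$ small,
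$$M'=\{p\in M:\ |f(p)-f(C_i)|\geq\delta\text{ for all }i\}$$
is a compact manifold whose boundary is transverse to $X$. It contains all the other classes and no singularity.

Glue two copies of $M'$, carrying $X$ and $-X$, along collars given by the flow. We obtain a non-singular vector field on a closed manifold, and we approximate it by a hyperbolic one. Restrict the latter to the first copy, and extend it to a vector field $Y$ on $M$ close to $X$. The levels $f=f(C_i)\pm\delta$ still bound trapping regions. So each class of $Y$ either lies in $M'$ or is close to some $C_i$. The classes of the first kind form a hyperbolic set, and the others lie in singular hyperbolic sets. Hence $Y$ is singular hyperbolic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.surface}]
Given a non-empty open set $O$ of the surface, the diffeomorphisms for which $O$ meets the basin of a hyperbolic attractor form an open set. It is also dense. Indeed, suspend a smooth diffeomorphism and approximate the suspension by a vector field in $\cG$. The return map is $C^1$-close to the diffeomorphism, and the basins of its hyperbolic attractors are dense by the Main Theorem. We intersect these sets over a countable basis. Finally, the stable manifold of any periodic orbit of a hyperbolic attractor is dense in its basin.
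\end{proof}

\end{document}
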